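\documentclass[reqno,a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lettertheorem}{Theorem}
\renewcommand{\thelettertheorem}{\Alph{lettertheorem}}
\numberwithin{equation}{section}

\newcommand{\B}{\mathbb{B}}
\newcommand{\Bc}{\overline{\mathbb{B}}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\DD}{\widehat{\mathcal{D}}}
\newcommand{\Hol}{\mathcal{H}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Rr}{\mathcal{R}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\om}{\omega}
\newcommand{\omg}{\widehat{\omega}}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title[Finite weak factorization on the ball]{Finite weak factorization of Hardy and weighted Bergman spaces on the unit ball}
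\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Every function in the Hardy space $H^1$ of the unit ball of $\C^d$ is shown to be a sum of a fixed finite number of products of two $H^2$-functions. The least such number lies between $d/4$ and $52d+53$. Upper and lower bounds linear in $d$ are obtained for all exponents, and also for the Bergman spaces induced by radial doubling weights.
\end{abstract}

\maketitle

\section{Introduction and main results}

Let $\Hol(\B)$ be the space of holomorphic functions in the unit ball $\B=\B_d$ of $\C^d$, and let $\sigma$ be the normalized surface measure on $\Sp=\partial\B$. For $0<p<\infty$ and $0\le r<1$, put
$$
M_p^p(r,f)=\int_\Sp|f(r\zeta)|^p\,d\sigma(\zeta),\qquad M_p(1,f)=\sup_{r<1}M_p(r,f).
$$
Given a Borel probability measure $\om$ on $[0,1]$, the space $A^p_\om$ consists of the functions $f\in\Hol(\B)$ with
$$
\|f\|_p^p=\int_{[0,1]}M_p^p(r,f)\,d\om(r)<\infty .
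$$
We write $\om\in\DD$ if the tail $\omg(r)=\om([r,1])$ satisfies $0<\omg(r)\le C\,\omg\left(\frac{1+r}2\right)$ for all $0\le r<1$. The point mass at $1$ belongs to $\DD$ and gives the Hardy space $H^p$. The absolutely continuous members of $\DD$ give the Bergman spaces induced by radial doubling weights, the standard spaces $A^p_\alpha$ among them.

Let $1/p=1/p_1+1/p_2$. If $d=1$, each $f\in A^p_\om$ is a product of a function in $A^{p_1}_\om$ and a function in $A^{p_2}_\om$. This is due to F.~Riesz for Hardy spaces, to Horowitz \cite{Ho} for standard weights, and to Korhonen and R\"atty\"a \cite{KR} for doubling weights. For $d\ge2$, Gowda \cite{Go} proved that such a factorization fails in Hardy and standard Bergman spaces. The substitute is the theorem of Coifman, Rochberg and Weiss \cite{CRW}, by which each $f\in H^1$ can be written as
\begin{equation}\label{crw}
f=\sum_{l=1}^\infty g_lh_l,\qquad \sum_{l=1}^\infty\|g_l\|_{H^2}\|h_l\|_{H^2}\le C\|f\|_{H^1}.
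\end{equation}
These two results leave open whether the series in \eqref{crw} can be replaced by a finite sum and, if so, how many terms are needed. To the best of our knowledge, this has not been answered for any $d\ge2$.

The aim of this paper is to show that finitely many terms suffice, and to find the order of growth of their number. Throughout, we write
$$
\vartheta=\min\left\{\frac p{p_1},\frac p{p_2}\right\}\in\left(0,\tfrac12\right].
$$

\begin{theorem}\label{upper}
Let $0<p,p_1,p_2<\infty$ with $1/p=1/p_1+1/p_2$, let $\om\in\DD$, and put
$$
N=1+4(d+1)\left(\lfloor 6/\vartheta\rfloor+1\right).
$$
Then there exists $C=C(d,p_1,p_2,\om)$ such that each $f\in A^p_\om$ can be written as
$$
f=\sum_{l=1}^Ng_lh_l,\qquad \|g_l\|_{p_1}\le C\|f\|_p^{p/p_1},\quad\|h_l\|_{p_2}\le C\|f\|_p^{p/p_2},
$$
with $g_l\in A^{p_1}_\om$ and $h_l\in A^{p_2}_\om$.
\end{theorem}

Weak factorization with infinitely many terms has been extended in many directions; see \cite{GL} for $H^p$ with $p<1$, \cite{PZ} for Bergman spaces with $p>1$, and \cite{Tent} for recent work on tent spaces. The usual proofs rest on atomic decompositions or on duality with small Hankel operators. The first method spends one product on each atom. The second sees only the closed convex hull of the set of products. Hence neither limits the number of terms. In the weak product of a complete Pick space a single product suffices, by the results of Jury and Martin \cite{JM} and Hartz \cite{Ha}, but $H^2$ is not such a space when $d\ge2$.

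Our proof starts from a device of Pel\'aez and R\"atty\"a \cite{PR}. In order to test small Hankel operators, they split a Bergman kernel $B_w$ on the disc as
$$
B_w(z)=\big[(1-\overline wz)^nB_w(z)\big]\cdot(1-\overline wz)^{-n},
$$
and showed that the modified kernel in brackets still obeys sharp norm estimates. A similar division of a single atom underlies \eqref{crw}. We apply the device to all the pieces of a stopping time decomposition at once, and add up the kernels $(1-\langle z,w\rangle)^{-n}$ of well separated pieces into one factor. The norm estimate for the modified kernels then shows that the cross terms are small. This yields an approximate factorization with $N$ terms. Iterating it would again produce infinitely many terms, so we arrange that it depends continuously on $f$ and remove the error by a fixed point theorem.

The second main result shows that the linear dependence on $d$ is of the right order. We know of no earlier lower bound beyond Gowda's $N\ge2$.

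\begin{theorem}\label{lower}
Let $p,p_1,p_2$ and $\om$ be as in Theorem~\ref{upper}, and let $1\le N<\vartheta d/2$ be an integer. Then there exists $f\in A^p_\om$ which is not of the form $\sum_{l=1}^Ng_lh_l$ with $g_l\in A^{p_1}_\om$ and $h_l\in A^{p_2}_\om$.
\end{theorem}

In particular, the least number $N(d)$ of terms which suffices in \eqref{crw} satisfies
$$
\frac d4\le N(d)\le52d+53 .
$$
We have not tried to optimize the constants, and we do not determine $N(d)$ exactly. The proof of Theorem~\ref{lower} is an analytic counterpart of the fact that a form which is a sum of few products has a large singular locus; see \cite{AH}.

Section~\ref{s2} contains the estimates for modified kernels and for their sums. Theorems~\ref{upper} and~\ref{lower} are proved in Section~\ref{s3}, and Section~\ref{s4} gives an application to sums of powers.

We write $A\lesssim B$ if $A\le CB$ for a constant $C$ depending only on $d$, $\om$ and the exponents involved, and $A\asymp B$ if $A\lesssim B\lesssim A$. For $x,y\in\C^n$ we put $x\cdot y=\sum_lx_ly_l$, and $u_r(z)=u(rz)$ denotes a dilate of $u$.

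\section{Estimates for sums of modified kernels}\label{s2}

For $z,w\in\Bc$, let $[z,w]=|1-\langle z,w\rangle|$ and $\delta(z)=1-|z|^2$. By \cite[Proposition~5.1.2]{Ru} and an elementary estimate,
\begin{equation}\label{tri}
[z,w]^{1/2}\le[z,x]^{1/2}+[x,w]^{1/2},\qquad 1-|z|\le[z,w]\le2[rz,w],
\end{equation}
for $z,w,x\in\Bc$ and $0\le r\le1$. We use \eqref{tri} without further mention. Put
$$
E_w(z)=\frac{\delta(w)}{1-\langle z,w\rangle},\qquad d\tau=\delta^{-d-1}dV,\qquad R=\sum_{i=1}^dz_i\partial_i,
$$
where $w\in\B$ and $V$ is the volume measure. Note that $|E_w|\le2$.

Let $\mu$ be the image of $\om\times\sigma$ under $(r,\zeta)\mapsto r\zeta$. It is a probability measure on $\Bc$, and $\|f\|_q$ is the norm of $f$ in $L^q(\mu)$, boundary values being used if $\om(\{1\})>0$. We write $\|\cdot\|_q$ for this norm on all of $L^q(\mu)$. If the moduli of the terms of a series in $A^q_\om$ add up to a function in $L^q(\mu)$, then the series converges in $A^q_\om$ by dominated convergence.

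Set $\omg(r)=1$ for $r\le0$. Since $\om\in\DD$, there is $\beta\ge0$ such that
\begin{equation}\label{doub}
\omg(1-Kt)\lesssim K^\beta\,\omg(1-t),\qquad K\ge1,\quad t>0 .
\end{equation}
Let $\nu(t)=t^d\,\omg(1-t)$. The boxes $Q(\zeta,t)=\{z\in\Bc:[z,\zeta]\le t\}$, $\zeta\in\Sp$, have measure $\mu(Q(\zeta,t))\asymp\nu(t)$ for $0<t\le2$. By the Vitali covering argument, the maximal operator $\mathcal M$ formed with $\mu$ and these boxes is bounded on $L^q(\mu)$ for $q>1$. For $w\in\B\setminus\{0\}$ put $Q_w=Q\big(w/|w|,2(1-|w|)\big)$. Then $w\in Q_w$, and $[z,w]\le3(1-|w|)$ for $z\in Q_w$. A decomposition into dyadic dilates of $Q_w$ gives
\begin{equation}\label{max}
\int|E_w|^b\phi\,d\mu\lesssim\mu(Q_w)\inf_{Q_w}\mathcal M\phi,\qquad b>d+\beta,\quad\phi\ge0 .
\end{equation}
The growth estimate for $H^q$, applied to $f_r$ with $r=(1+|z|)/2$, gives
\begin{equation}\label{point}
|f(z)|\lesssim\nu(1-|z|)^{-1/q}\|f\|_q,\qquad z\in\B .
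\end{equation}

We fix an integer $k>8(d+\beta)\max\{1,1/p\}$, and set
$$
a=10k,\qquad M=2a+2k,\qquad q_0=2+\frac{2p}\vartheta .
$$
For $u\in\Hol(\B)$ and a measurable function $F$ on $\B$, define
$$
\Rr u=\delta^k\sum_{i=0}^k|R^iu|,\qquad \G F(z)=\left(\int_\B|F(v)|^2|E_v(z)|^k\,d\tau(v)\right)^{1/2},\quad z\in\Bc .
$$
Let $\Gamma(\zeta)=\{z\in\B:[z,\zeta]<\delta(z)\}$. The first equivalence in the next result is the area theorem of \cite{AB}, the term $i=0$ being controlled by the admissible maximal function. The second is the change of aperture estimate; see \cite{Ar,Pa}.

\begin{lettertheorem}\label{area}
Let $0<q<\infty$ and $\lambda>d\max\{1,2/q\}$. Then, for all $u\in\Hol(\B)$,
\begin{align*}
\|u\|_{H^q}^q&\asymp\int_\Sp\left(\int_{\Gamma(\zeta)}(\Rr u)^2\,d\tau\right)^{q/2}d\sigma(\zeta)\\
&\asymp\int_\Sp\left(\int_\B(\Rr u)^2(v)\,|E_v(\zeta)|^\lambda\,d\tau(v)\right)^{q/2}d\sigma(\zeta).
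\end{align*}
\end{lettertheorem}

We first represent a function as an integral of kernels. Let $D=\prod_{i=0}^{k-1}(R+M+i)$.

\begin{lemma}\label{analysis}
There is a constant $c>0$ such that, for each $u$ holomorphic in a neighbourhood of $\Bc$, the function $F=c\,\delta^kDu$ satisfies
$$
u=\int_\B F(v)E_v^M\,d\tau(v)\qquad\text{and}\qquad\|\G F\|_p\lesssim\|u\|_p .
$$
\end{lemma}

\begin{proof}
The operator $D$ is injective, and it maps $(1-\langle z,v\rangle)^{-M}$ to a constant multiple of $(1-\langle z,v\rangle)^{-M-k}$. So the identity is the reproducing formula for $Du$ with respect to the weight $\delta^{M+k-d-1}$.

Let $0\le r<1$, and for $n\ge0$ put $s_n=2^{-n}(1-r)$ and $r_n=1-s_n/2$. Split $\B$ into $\Omega_0=\{1-|v|\ge s_0\}$ and $\Omega_n=\{s_n\le1-|v|<s_{n-1}\}$, $n\ge1$. If $v=r_nx\in\Omega_n$, then $\delta(x)\asymp\delta(v)$ and $|F(v)|\lesssim\Rr(u_{r_n})(x)$. Moreover,
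$$
|E_v(r\zeta)|\lesssim\min\{2^{-n},|E_x(\zeta)|\},\qquad\zeta\in\Sp,
$$
and hence $|E_v(r\zeta)|^k\lesssim2^{-nk/2}|E_x(\zeta)|^{k/2}$. Theorem~\ref{area} with $\lambda=k/2$ now yields
$$
\int_\Sp\G F(r\zeta)^p\,d\sigma(\zeta)\lesssim\sum_{n\ge0}2^{-nkp/8}M_p^p(r_n,u).
$$
By Theorem~\ref{area} this also holds for $r=1$, with $r_n=1$. By \eqref{doub},
$$
\om(\{r:r_n\ge y\})=\omg\big(1-2^{n+1}(1-y)\big)\lesssim2^{n\beta}\,\omg(y),\qquad 0\le y<1 .
$$
Since the integral means increase, it follows that $\int M_p^p(r_n,u)\,d\om(r)\lesssim2^{n\beta}\|u\|_p^p$. As $kp/8>\beta$, summing over $n$ completes the proof.
\end{proof}

The next lemma is our version of the modified kernel estimate of \cite{PR}. It allows the kernels $E_v^M$ to be multiplied by growing factors such as $(1-\langle z,w\rangle)^{2a}$.

\begin{lemma}\label{synthesis}
Let $0<q<\infty$, and let $F$ be bounded and measurable on $\B$. Let $\varphi_v\in\Hol(\B)$ depend measurably on $v$, and assume that
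\begin{equation}\label{mod}
\delta(v)^i|R^i\varphi_v(z)|\le K|E_v(z)|^{-2a},\qquad z\in\B,\quad0\le i\le k,
\end{equation}
whenever $F(v)\ne0$. Then $u=\int_\B F(v)\varphi_vE_v^M\,d\tau(v)$ satisfies $\|u\|_q\lesssim K\|\G F\|_q$.
\end{lemma}

\begin{proof}
We may take $K=1$. Since $\delta(v)^i|R^iE_v^M|\lesssim|E_v|^M$, the Leibniz rule gives
$$
|R^i(\varphi_vE_v^M)(z)|\lesssim\frac{|E_v(z)|^{2k}}{\delta(v)^k}=\frac{\delta(v)^k}{[z,v]^{2k}},\qquad 0\le i\le k .
$$
Let $0\le r\le1$. By \cite[Proposition~1.4.10]{Ru}, $\int_\B\delta(v)^k[rz,v]^{-2k}\,d\tau(v)\lesssim\delta(z)^{-k}$. Hence the Cauchy--Schwarz inequality yields
$$
\Rr(u_r)(z)^2\lesssim\int_\B|F(v)|^2\frac{\delta(z)^k\delta(v)^k}{[rz,v]^{2k}}\,d\tau(v).
$$
If $z\in\Gamma(\zeta)$, then $[rz,v]\gtrsim[r\zeta,v]+\delta(z)$. Also $\tau(\Gamma(\zeta)\cap\{t/2<\delta\le t\})\lesssim1$ for all $t$. Therefore
$$
\int_{\Gamma(\zeta)}\frac{\delta(z)^k}{[rz,v]^{2k}}\,d\tau(z)\lesssim\frac1{[r\zeta,v]^k},
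$$
and so $\int_{\Gamma(\zeta)}\Rr(u_r)^2\,d\tau\lesssim\G F(r\zeta)^2$. Apply Theorem~\ref{area} to $u_r$, and integrate with respect to $\om$.
\end{proof}

To add up the pieces we use a standard duality argument; compare \cite{GK}.

\begin{lemma}\label{sums}
Let $U\ge0$ satisfy $\|U\|_p\le1$, and let $\Lambda\ge2$. For each $j\ge0$, let $\W_j\subset\B\setminus\{0\}$ be a countable set with
\begin{equation}\label{overlap}
\sum_{w\in\W_j}\one_{Q_w}\lesssim\one_{\{U>\Lambda^j\}} .
\end{equation}
If $u_{j,w}\ge0$ and $\|u_{j,w}\|_{q_0}^{q_0}\lesssim\mu(Q_w)$, then
$$
\Big\|\sum_{j\ge0}\Lambda^{sj}\sum_{w\in\W_j}u_{j,w}|E_w|^k\Big\|_{p/s}\lesssim1,\qquad\frac\vartheta2\le s\le1,
$$
with a constant independent of $\Lambda$ and $U$.
\end{lemma}

\begin{proof}
Put $q=p/s$, so that $p\le q<q_0$. Suppose first that $q\le1$. H\"older's inequality and \eqref{max} give $\|u_{j,w}|E_w|^k\|_q^q\lesssim\mu(Q_w)$. Thus the $q$th power of the norm is dominated by $\sum_j\Lambda^{pj}\mu(\{U>\Lambda^j\})\lesssim1$.

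Suppose now that $q>1$, and let $\phi\ge0$ with $\|\phi\|_{q'}\le1$. The function $\psi=\mathcal M(\phi^{q_0'})^{1/q_0'}$ satisfies $\|\psi\|_{q'}\lesssim1$, because $q'>q_0'$. H\"older's inequality and \eqref{max} give
$$
\int u_{j,w}|E_w|^k\phi\,d\mu\lesssim\mu(Q_w)\inf_{Q_w}\psi\le\int_{Q_w}\psi\,d\mu .
$$
By \eqref{overlap}, the sum of these integrals with the coefficients $\Lambda^{sj}$ is dominated by $\int U^s\psi\,d\mu\lesssim1$.
\end{proof}

We finally need $d+1$ sums of kernels with no common zero near the sphere, uniformly in the scale. Aleksandrov \cite{Al}, building on \cite{RW}, constructed families of this kind with a number of members depending on $d$. That a generic choice should allow $d+1$ members is in the spirit of Donaldson's transversality theorem \cite{Do}. We use the Lov\'asz local lemma \cite[Corollary~5.1.2]{AS}.

\begin{lettertheorem}\label{lll}
Consider finitely many events, each of probability at most $\pi_0$, and each mutually independent of all but at most $\Delta$ of the others. If $e\pi_0(\Delta+1)\le1$, then with positive probability none of them occurs.
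\end{lettertheorem}

For $0<t\le1/2$, choose a maximal set of points $\zeta\in\Sp$ such that $[\zeta,\zeta']>t$ for distinct members, and let $Z(t)$ consist of the corresponding points $(1-t)\zeta$. The boxes $Q_w$, $w\in Z(t)$, cover $\{1-|z|\le t\}$ with bounded overlap. For $z\in\Bc$ and $T\ge1$, at most $CT^d$ points $w\in Z(t)$ satisfy $[z,w]\le Tt$. Consequently,
\begin{equation}\label{tail}
\sum_{w\in Z(t),\ [z,w]\ge Tt}|E_w(z)|^b\lesssim T^{d-b},\qquad b>d,\quad T\ge1 .
\end{equation}
For $T=\max\{1,(1-|z|)/t\}$ the sum extends over all of $Z(t)$. In the next lemma $a$ may be any integer larger than $d$.

\begin{lemma}\label{zero}
There is $\eta\in(0,1)$ with the following property. For each $0<t\le1/2$ there exist $c_w\in\C^{d+1}$ with $|c_w|\le1$ such that $P=\sum_{w\in Z(t)}c_wE_w^{2a}$ satisfies
\begin{equation}\label{Plow}
|P(z)|\ge\eta,\qquad 0\le1-|z|\le\eta t .
\end{equation}
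Moreover, for $z,x\in\Bc$ and $0\le i\le k$,
\begin{equation}\label{Pup}
\begin{gathered}
|P(z)|\lesssim\min\Big\{1,\frac t{1-|z|}\Big\}^{2a-d},\qquad|R^iP(z)|\lesssim t^{-i},\\
|P(z)-P(x)|\lesssim\left(\frac{[z,x]}t\right)^{1/2}.
\end{gathered}
\end{equation}
\end{lemma}

\begin{proof}
We first check \eqref{Pup} for arbitrary coefficients with $|c_w|\le1$. The first two estimates follow from \eqref{tail}. For the third we may assume that $[z,x]\le t/100$. Since $|z-x|^2\le2[z,x]$ and $[z,w]\ge t$,
\begin{align*}
|\langle z-x,w\rangle|&\le|z-x||w-z|+|\langle z-x,z\rangle|\\
&\le2[z,x]^{1/2}[z,w]^{1/2}+3[z,x]\le5\left(\frac{[z,x]}t\right)^{1/2}[z,w].
\end{align*}
Hence $|E_w^{2a}(z)-E_w^{2a}(x)|\lesssim([z,x]/t)^{1/2}|E_w(z)|^{2a}$, and we sum by \eqref{tail}.

Now let the $c_w$ be independent and uniformly distributed in the unit ball of $\C^{d+1}$. Let $T$ be large and $\varepsilon=T^{-d}$. For $w\in Z(t)$, put
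$$
P^w=\sum_{[w,w']\le Tt}c_{w'}E_{w'}^{2a},
$$
and let $\mathcal A_w$ be the event that $|P^w|\le\varepsilon$ somewhere on $Q_w\cap\Sp$. The set $Q_w\cap\Sp$ contains $O(\varepsilon^{-2d})$ points $\xi$ such that each of its points $\zeta$ satisfies $[\zeta,\xi]\le\varepsilon^2t$ for one of them. By \eqref{Pup}, the event $\mathcal A_w$ forces $|P^w(\xi)|\lesssim\varepsilon$ for some such $\xi$. As $|E_w(\xi)|\ge1/3$, conditioning on all the coefficients except $c_w$ shows that this has probability $O(\varepsilon^{2d+2})$ for each $\xi$. Thus $\mathcal A_w$ has probability $O(T^{-2d})$.

The event $\mathcal A_w$ shares coefficients with only $O(T^d)$ of the other events. So, if $T$ is large, independently of $t$, Theorem~\ref{lll} provides coefficients for which no $\mathcal A_w$ occurs. By \eqref{tail}, $|P-P^w|\lesssim T^{d-2a}$ on $Q_w\cap\Sp$. Since $a>d$, we obtain $|P|\ge\varepsilon/2$ on $\Sp$ for large $T$. The last estimate in \eqref{Pup}, with $x=z/|z|$, gives \eqref{Plow} for a small $\eta$.
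\end{proof}

\section{Proofs of the main results}\label{s3}

Most of the work goes into the following approximate factorization. Its first step is a continuous version of the tent decomposition of Coifman, Meyer and Stein \cite{CMS}. We write $\theta=p/p_1$.

\begin{proposition}\label{approx}
Let $p,p_1,p_2,\om$ and $N$ be as in Theorem~\ref{upper}, and let $\varepsilon>0$. Then there are a constant $C$ and maps $u\mapsto g(u)$, $u\mapsto h(u)$, from the functions holomorphic in a neighbourhood of $\Bc$ into $\Hol(\B)^N$, such that:
\begin{itemize}
\item[\rm(i)] $\|g(u)\|_{p_1}\le C\|u\|_p^\theta$ and $\|h(u)\|_{p_2}\le C\|u\|_p^{1-\theta}$;
\item[\rm(ii)] $\|u-g(u)\cdot h(u)\|_p\le\varepsilon\|u\|_p$;
\item[\rm(iii)] if $u_n\to u$ uniformly in a neighbourhood of $\Bc$, then $g(u_n)\to g(u)$ and $h(u_n)\to h(u)$ locally uniformly in $\B$.
\end{itemize}
\end{proposition}

\begin{proof}
Let $F$ be as in Lemma~\ref{analysis}, and put $U=\G F$. Since $F$ is bounded by a multiple of $\delta^k$, the function $U$ is continuous on $\Bc$. It is positive unless $u=0$. We define $g$ and $h$ when $\|U\|_p=1$, and extend them by $g(\lambda u)=\lambda^\theta g(u)$ and $h(\lambda u)=\lambda^{1-\theta}h(u)$ for $\lambda\ge0$. By Lemma~\ref{analysis}, $\|U\|_p=1$ implies $\|u\|_p\gtrsim1$. So for (i) and (ii) it is enough to bound the factors by a constant and the error by an arbitrarily small constant.

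Let $0<\rho\le\min\{\eta,2^{-10}\}$ be a parameter to be chosen at the end. All implicit constants below are independent of $\rho$ and $u$. Put
$$
\Lambda=\rho^{-3k},\qquad L=\lfloor6/\vartheta\rfloor+1 .
$$
For $m\ge1$, let $Z_m=Z(\rho^m)$, and let $P_m=\sum_{w\in Z_m}c_wE_w^{2a}$ be given by Lemma~\ref{zero}. Fix a measurable partition of $\{v\in\B:1-|v|\le\rho^m\}$ into sets $\Delta_w\subset Q_w$, $w\in Z_m$. None of these choices depends on $u$. Below, $m$ and $m'$ always denote the indices with $w\in Z_m$ and $w'\in Z_{m'}$.

\medskip
\emph{Step 1: Decomposition into levels.} For $j\ge0$ and $z\in\Bc$, define $t_j(z)$ by
$$
t_j(z)^{1/2}=\min_{x\in\Bc}\left([z,x]^{1/2}+2\log^+_\Lambda\frac{U(x)}{\Lambda^j}\right).
$$
Since $\min U\le1$, we have $1-|z|\le t_j(z)\le2$. Clearly $t_{j+1}\le t_j$. Furthermore:
\begin{itemize}
\item[(a)] $|t_j(z)^{1/2}-t_j(z')^{1/2}|\le[z,z']^{1/2}$;
\item[(b)] if $U(z)\le\Lambda^j$, then $t_j(z)\le\delta(z)$;
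\item[(c)] for each $z$ there is $x\in\Bc$ with $U(x)\le\Lambda^{j+1}$ and $[z,x]\le t_j(z)$.
\end{itemize}
For (b) take $x=z$, and for (c) take a minimizing point. Write $t_j=\rho^{\ell_j}$, so that $\ell_j\ge-1/10$. Any two points of $Q_w$ satisfy $[z,z']\le8\rho^m$. Hence (a) and $\rho\le2^{-10}$ imply:
\begin{itemize}
\item[(d)] if $\ell_j\le m-1$ at some point of $Q_w$, then $\ell_j$ oscillates by at most $1/10$ on $Q_w$.
\end{itemize}

Let $\kappa$ be continuous and non-increasing, with $\kappa=1$ on $[0,1/2]$ and $\kappa=0$ on $[1,\infty)$. Define on $\B$
$$
\kappa_{-1}=1,\qquad\kappa_j=\kappa\left(\frac\delta{\rho^5t_j}\right)\quad(j\ge0),\qquad F_j=(\kappa_j-\kappa_{j+1})F\quad(j\ge-1).
$$
Then $\kappa_{j+1}\le\kappa_j$, and (b) shows that $\kappa_j=0$ once $\Lambda^j\ge\max U$. Thus $F=\sum_{j\ge-1}F_j$ is a finite sum. We claim that
\begin{equation}\label{stopped}
\G F_j(z)\lesssim\Lambda^{j+3},\qquad z\in\Bc,\quad j\ge-1 .
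\end{equation}
Indeed, by (c) there is $x$ with $U(x)\le\Lambda^{j+2}$ and $[z,x]\le t_{j+1}(z)$. If $F_j(v)\ne0$, then $\kappa_{j+1}(v)<1$, and so $t_{j+1}(v)\le2\rho^{-5}\delta(v)\le4\rho^{-5}[z,v]$. By (a),
$$
[v,x]^{1/2}\le[v,z]^{1/2}+t_{j+1}(z)^{1/2}\le2[v,z]^{1/2}+t_{j+1}(v)^{1/2}\lesssim\big(\rho^{-5}[z,v]\big)^{1/2}.
$$
Hence $|E_v(z)|\lesssim\rho^{-5}|E_v(x)|$, and $\G F_j(z)\lesssim\rho^{-5k/2}U(x)\le\Lambda^{j+3}$.

\medskip
\emph{Step 2: The factors.} Let $\chi(y)=\max\{0,1-|y-3|\}$. This function vanishes outside $(2,4)$, and $\sum_{m\ge1}\chi(m-\ell_j)=1$ on $\B$. If $j\ge0$ and $F_j(v)\chi(m-\ell_j(v))\ne0$, then
\begin{equation}\label{deep}
\delta(v)\le\rho^5t_j(v)\le\rho^{m+1}.
\end{equation}
At such points $|P_m(v)|\ge\eta$ by \eqref{Plow}. For $j\ge0$ and $w\in Z_m$, put
$$
F_{j,w}=F_j\,\chi(m-\ell_j)\,\one_{\Delta_w},\qquad H_{j,w}=F_{j,w}\frac{\overline{P_m}}{|P_m|^2},\qquad h_{j,w}=\int_\B H_{j,w}(v)E_v^M\,d\tau(v),
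$$
where $H_{j,w}=0$ wherever $F_{j,w}=0$. Then $\sum_wF_{j,w}=F_j$ and $P_m\cdot H_{j,w}=F_{j,w}$.

Let $\gamma:\mathbb R\to[0,1]$ be continuous, equal to $1$ on $[3/2,9/2]$ and to $0$ outside $(1,5)$. Put
$$
\gamma_j(w)=\gamma(m-\ell_j(w)),\qquad\W_j=\{w:\gamma_j(w)\ne0\}.
$$
By (d),
\begin{equation}\label{active}
F_{j,w}\not\equiv0\quad\Longrightarrow\quad\frac{19}{10}\le m-\ell_j(w)\le\frac{41}{10}\quad\Longrightarrow\quad\gamma_j(w)=1 .
\end{equation}
Sort the pairs $(j,w)$ into $4L$ classes $I$ according to $j$ modulo $L$ and $m$ modulo $4$. Define the $\C^{d+1}$-valued functions
$$
g_I=\sum_{(j,w)\in I}\Lambda^{\theta j}\gamma_j(w)\,c_wE_w^{2a},\qquad h_I=\sum_{(j,w)\in I}\Lambda^{-\theta j}h_{j,w},
$$
and the scalar functions $g_0=1$ and $h_0=\int_\B F_{-1}(v)E_v^M\,d\tau(v)$. Together they form $g(u)$ and $h(u)$, which have $1+4L(d+1)=N$ components each. All the series converge absolutely and locally uniformly in $\B$, by \eqref{tail} and because $\sum_{j,w}|H_{j,w}|\lesssim|F|$.

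\medskip
\emph{Step 3: Norm estimates.} If $w\in\W_j$ and $z\in Q_w$, then (d) gives $9/10\le m-\ell_j(z)\le51/10$. In particular $t_j(z)>\delta(z)$, and so $U(z)>\Lambda^j$ by (b). Moreover, for given $z$ and $j$, at most five values of $m$ are possible. Thus \eqref{overlap} holds.

Next we show that
\begin{equation}\label{molecule}
\big\|E_w^{-2a}h_{j,w}\big\|_{q_0}^{q_0}\lesssim\Lambda^{(j+3)q_0}\mu(Q_w).
\end{equation}
If $v\in Q_w\cap\B$, then $\delta(v)\lesssim\delta(w)$ and $[z,w]\lesssim[z,v]+\delta(w)$. Hence $|E_w|^{-1}\lesssim|E_v|^{-1}$. Since also $\delta(w)^i|R^iE_w^{-2a}|\lesssim|E_w|^{-2a}$, the polynomial $\varphi_v=E_w^{-2a}$ satisfies \eqref{mod} with $K\lesssim1$. Lemma~\ref{synthesis} gives
$$
\big\|E_w^{-2a}h_{j,w}\big\|_{q_0}\lesssim\|\G F_{j,w}\|_{q_0}.
$$
We have $\G F_{j,w}\lesssim\Lambda^{j+3}|E_w|^{k/2}$. At points $z$ with $[z,w]\le12\rho^m$ this is immediate from \eqref{stopped}. At the other points, $[z,v]\ge[z,w]/4$ for $v\in Q_w$, so that $|E_v(z)|\lesssim|E_w(z)||E_v(w)|$, and we apply \eqref{stopped} at the point $w$. Now \eqref{molecule} follows from \eqref{max}.

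Put
$$
X_j=\sum_{w\in\W_j}|E_w|^a,\qquad Y_j=\sum_{w\in\W_j}|h_{j,w}||E_w|^{-a}.
$$
By \eqref{active}, $h_{j,w}=0$ for $w\notin\W_j$. Apply Lemma~\ref{sums}, first with $u_{j,w}=|E_w|^{a-k}$ and then with $u_{j,w}=\Lambda^{-j-3}|E_w^{-2a}h_{j,w}|$. For $\vartheta/2\le s\le1$ we obtain
\begin{equation}\label{XY}
\Big\|\sum_j\Lambda^{sj}X_j\Big\|_{p/s}\lesssim1,\qquad\Big\|\sum_j\Lambda^{(s-1)j}Y_j\Big\|_{p/s}\lesssim\Lambda^3 .
\end{equation}
The choices $s=\theta$ and $s=1-\theta$ give $\|g_I\|_{p_1}\lesssim1$ and $\|h_I\|_{p_2}\lesssim\Lambda^3$. Lemma~\ref{synthesis} and \eqref{stopped} give $\|h_0\|_{p_2}\lesssim\Lambda^2$. This proves (i) for each fixed $\rho$. By H\"older's inequality, \eqref{XY} also yields
\begin{equation}\label{prod}
\Big\|\sum_{j,j'}\Lambda^{s(j'-j)}X_{j'}Y_j\Big\|_p\lesssim\Lambda^3,\qquad\frac\vartheta2\le s\le1-\frac\vartheta2 .
\end{equation}

\medskip
\emph{Step 4: The error.} Expanding the products, we get $g(u)\cdot h(u)-u=\E_1+\E_2+\E_3$, where
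\begin{align*}
\E_1&=\sum_{j,w}\int_\B H_{j,w}(v)\cdot\big(P_m-P_m(v)\big)E_v^M\,d\tau(v),\\
\E_2&=\sum_{j,w}\ \sum_{w':\,m'\equiv m}\big(\gamma_j(w')-\one_{\{m'=m\}}\big)\,h_{j,w}\cdot c_{w'}E_{w'}^{2a},\\
\E_3&=\sum_{j,w}\ \sum_{j'\equiv j,\ j'\ne j}\ \sum_{w':\,m'\equiv m}\Lambda^{\theta(j'-j)}\gamma_{j'}(w')\,h_{j,w}\cdot c_{w'}E_{w'}^{2a}.
\end{align*}
Here $j,j'\ge0$, and the congruences are modulo $4$ for $m$ and modulo $L$ for $j$.

If $F_{j,w}(v)\ne0$, then \eqref{deep} and \eqref{Pup} give
$$
|P_m(z)-P_m(v)|\lesssim\rho^{1/2}|E_v(z)|^{-1/2},\qquad\delta(v)^i|R^iP_m(z)|\lesssim\rho,\quad1\le i\le k .
$$
Since $\sum_{j,w}|H_{j,w}|\lesssim|F|$, we can write $\E_1=\int_\B F(v)\varphi_vE_v^M\,d\tau(v)$, where $\varphi_v$ satisfies \eqref{mod} with $K\lesssim\rho^{1/2}$. Lemma~\ref{synthesis} yields
$$
\|\E_1\|_p\lesssim\rho^{1/2}.
$$

Consider a nonzero term of $\E_2$. Either $m'=m$ and $m-\ell_j(w')\notin[3/2,9/2]$, or $|m'-m|\ge4$ and $w'\in\W_j$. In both cases \eqref{active} shows that $|\ell_j(w')-\ell_j(w)|\ge2/5$. So one of the numbers $t_j(w)$, $t_j(w')$ is at least $16$ times the other, and (a) gives
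$$
[w,w']\ge\frac12\max\{t_j(w),t_j(w')\}\ge\frac1{2\rho}\max\{\rho^m,\rho^{m'}\}.
$$
For each $z\in\Bc$, one of $[z,w]$, $[z,w']$ is at least $[w,w']/4$. Therefore $|E_wE_{w'}|\lesssim\rho$ on $\Bc$, and
$$
|h_{j,w}||E_{w'}|^{2a}\lesssim\rho^a\,|h_{j,w}||E_w|^{-a}\,|E_{w'}|^a .
$$
Sum over $w'\in\W_j\cup Z_m$, using \eqref{tail} for $Z_m$, and then over $w$ and $j$. This gives $|\E_2|\lesssim\rho^a\sum_j(1+X_j)Y_j$. By \eqref{XY} with $s=1$ and \eqref{prod} with $s=\theta$,
$$
\|\E_2\|_p\lesssim\rho^a\Lambda^3=\rho^k .
$$

In $\E_3$ we have $|j'-j|\ge L$. Hence $\Lambda^{\theta(j'-j)}\le\Lambda^{-\vartheta L/2}\Lambda^{s(j'-j)}$, with $s=\theta-\vartheta/2$ if $j'<j$ and $s=\theta+\vartheta/2$ if $j'>j$. Both values are allowed in \eqref{prod}, and so
$$
\|\E_3\|_p\lesssim\Lambda^{3-\vartheta L/2}.
$$
Since $\vartheta L/2>3$, all three errors tend to zero with $\rho$, uniformly in $u$. Fixing $\rho$ small enough, we obtain (ii).

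\medskip
\emph{Step 5: Continuity.} Let $u_n\to u\ne0$ uniformly in a neighbourhood of $\Bc$. Then the corresponding functions $F/\delta^k$ and $U$ converge uniformly. Hence the normalizing constants converge, and so do the functions $t_j$. Only boundedly many levels $j$ occur. Since $t_j\ge1-|z|>0$ in $\B$, the numbers $\gamma_j(w)$ and $H_{j,w}(v)$ converge for all $j$, $w$ and $v$. Now (iii) follows by dominated convergence, with the majorants noted at the end of Step~2. If $u=0$, then (iii) follows from (i) and \eqref{point}.
\end{proof}

The error is removed by the Leray--Schauder theorem in Schaefer's form \cite[Theorem~11.3]{GT}.

\begin{lettertheorem}\label{schaefer}
Let $T$ be a continuous map of a Banach space into itself which takes bounded sets to relatively compact sets. If the set of all $u$ with $u=\lambda T(u)$ for some $\lambda\in[0,1]$ is bounded, then $T$ has a fixed point.
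\end{lettertheorem}

\begin{proof}[Proof of Theorem~\ref{upper}]
Let $C_p$ be the constant in the quasi-triangle inequality for $\|\cdot\|_p$, and apply Proposition~\ref{approx} with $\varepsilon=1/(2C_p)$. Let $f\in A^p_\om$ and $0<r<1$. On the Banach space $\mathcal X$ of bounded holomorphic functions in $r^{-1/2}\B$, define
$$
T(u)(z)=\big(f+u-g(u)\cdot h(u)\big)(rz).
$$
Only the values of the function in parentheses on $r^{1/2}\B$ are involved. Hence $T$ is continuous by (iii). By (ii), \eqref{point} and Montel's theorem, $T$ takes bounded sets to relatively compact sets.

Suppose that $u=\lambda T(u)$ with $0\le\lambda\le1$. Dilations do not increase $\|\cdot\|_p$, and so
$$
\|u\|_p\le\|f+u-g(u)\cdot h(u)\|_p\le C_p\|f\|_p+\tfrac12\|u\|_p .
$$
Thus both $\|u\|_p$ and the middle term are at most $2C_p\|f\|_p$. By \eqref{point}, the norm of $u$ in $\mathcal X$ is then at most $C(r)\|f\|_p$. Theorem~\ref{schaefer} provides $u^r\in\mathcal X$ such that $\|u^r\|_p\le2C_p\|f\|_p$ and
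\begin{equation}\label{fixed}
u^r(z)=f(rz)+u^r(rz)-g(u^r)(rz)\cdot h(u^r)(rz),\qquad z\in\B .
\end{equation}
By (i) and \eqref{point}, the families $u^r$, $g(u^r)$ and $h(u^r)$ are normal in $\B$. Along a sequence $r\to1$ they converge locally uniformly to some $u$, $g$ and $h$. In the limit \eqref{fixed} reads $u=f+u-g\cdot h$, that is, $f=g\cdot h$. The norm estimates follow from (i) and Fatou's lemma.
\end{proof}

For the lower bound we construct a function which vanishes on a linear slice of the ball, and whose derivatives across the slice are large on a sequence of spheres.

\begin{proof}[Proof of Theorem~\ref{lower}]
Put $n=2N$, and choose $b$ with $n<b<\vartheta d$. Since $\vartheta\le1/2$, we have $2n+1\le d$. For $z\in\C^d$, write $z'=(z_1,\dots,z_n)$ and $z''=(z_{n+1},\dots,z_{2n+1})$. Let $\rho>0$ be small. Apply Lemma~\ref{zero} in dimension $n$ with $t=\rho^m$, $m\ge1$, to get $\eta$ and maps $P_m:\overline{\B_n}\to\C^{n+1}$. Define
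$$
\lambda_m=\rho^{-m/2}\left(\frac{\rho^{mb}}{\nu(\rho^m)}\right)^{1/p},\qquad\Phi=\sum_{m\ge1}\lambda_mP_m,\qquad f(z)=z''\cdot\Phi(z').
$$
Since $b<d$, the definition of $\nu$ and \eqref{doub} give
$$
\rho^{-i/2}\le\frac{\lambda_{m+i}}{\lambda_m}\lesssim\rho^{-ik},\qquad i\ge1 .
$$
Together with \eqref{Pup} and $2a-n-k\ge1$, this shows that the series for $\Phi$ converges locally uniformly in $\B_n$. It also shows that, on the sphere $1-|z'|=\eta\rho^m$, the terms other than the $m$th add up to $O(\rho^{1/2}\lambda_m)$. By \eqref{Plow}, we may therefore fix $\rho$ so small that
\begin{equation}\label{big}
|\Phi(z')|\ge\frac\eta2\lambda_m,\qquad1-|z'|=\eta\rho^m,\quad m\ge1 .
\end{equation}

We check that $f\in A^p_\om$. On $\Bc$ we have $|z''|\le\delta(z')^{1/2}$. If $z=r\zeta$, then $\delta(z')\ge\max\{1-r,\delta(\zeta')\}$, and $\sigma(\{\delta(\zeta')\le t\})\lesssim t^{d-n}$. Hence $\mu(\{\delta(z')\le t\})\lesssim t^{-n}\nu(t)$. Splitting $\Bc$ according to the dyadic size of $\delta(z')/\rho^m$, and using \eqref{Pup} and \eqref{doub}, we obtain
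$$
\|\lambda_m\,z''\cdot P_m(z')\|_p^p\lesssim\lambda_m^p\,\rho^{mp/2}\rho^{-mn}\nu(\rho^m)=\rho^{m(b-n)} .
$$
These norms decay geometrically, so $f\in A^p_\om$.

Suppose that $f=\sum_{l=1}^Ng_lh_l$ with $g_l\in A^{p_1}_\om$ and $h_l\in A^{p_2}_\om$. Consider
$$
G:\B_n\to\C^n,\qquad G(z')=(g_1,\dots,g_N,h_1,\dots,h_N)(z',0).
$$
Since $f(z',0)=0$, the image of $G$ lies in a quadric and has no interior point. A holomorphic map between domains of equal dimension is open at each point which is isolated in its fibre. Hence $0$ is not isolated in the analytic set $G^{-1}(G(0))$. Compact analytic subsets of $\B_n$ are finite \cite[Theorem~14.3.1]{Ru}, so the component of this set through $0$ is not compact. Being connected, it contains for each $m$ a point $x_m$ with $1-|x_m|=\eta\rho^m$.

Differentiating $f$ with respect to $z_{n+i}$ at $(x_m,0)$, we find that
$$
\Phi_i(x_m)=\sum_{l=1}^N\big(h_l(0)\,\partial_{n+i}g_l(x_m,0)+g_l(0)\,\partial_{n+i}h_l(x_m,0)\big),\qquad1\le i\le n+1 .
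$$
On the disc of radius $(\delta(x_m)/2)^{1/2}$ centred at $(x_m,0)$ in the direction $z_{n+i}$, we have $\delta\asymp\rho^m$. Cauchy's estimate and \eqref{point} therefore give
$$
|\Phi(x_m)|\le C\rho^{-m/2}\nu(\rho^m)^{-(1-\vartheta)/p},
$$
where $C$ is independent of $m$. Comparison with \eqref{big} yields
$$
\rho^{mb}\le C\nu(\rho^m)^\vartheta\le C\rho^{m\vartheta d},\qquad m\ge1 .
$$
This is impossible, because $b<\vartheta d$.
\end{proof}

\section{Sums of powers}\label{s4}

We close with a Waring type consequence of the main results.

\begin{corollary}
Let $0<p<\infty$, $\om\in\DD$, and let $n\ge2$ be an integer. There is $K=K(d,n)$ such that each $f\in A^p_\om$ can be written as
$$
f=\sum_{l=1}^Ku_l^n,\qquad u_l\in A^{np}_\om,\quad\|u_l\|_{np}^n\le C\|f\|_p,
$$
where $C=C(d,n,p,\om)$. For $n=2$, the least such $K$ satisfies $d/2-1\le K\le104d+106$.
\end{corollary}

\begin{proof}
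Apply Theorem~\ref{upper} $n-1$ times, each time splitting off a factor in $A^{np}_\om$. This writes $f$ as a sum of products $v_1\cdots v_n$ with $\|v_i\|_{np}\le C\|f\|_p^{1/n}$. The number of products depends only on $d$ and $n$. The polarization identity
$$
v_1\cdots v_n=\frac1{2^nn!}\sum_{\epsilon\in\{\pm1\}^n}\epsilon_1\cdots\epsilon_n\,(\epsilon_1v_1+\dots+\epsilon_nv_n)^n
$$
gives the first assertion, since the scalar coefficients have $n$th roots.

For $n=2$, each of the $52d+53$ products in Theorem~\ref{upper} is a sum of two squares. Conversely, $u^2+v^2=(u+iv)(u-iv)$, so a sum of $K$ squares is a sum of $\lceil K/2\rceil$ products. Theorem~\ref{lower} then gives $\lceil K/2\rceil\ge d/4$.
\end{proof}

\end{document}
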